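# Every Poisson manifold has a positive strict deformation quantization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rieffel asked which Poisson manifolds admit a strict (C\*-algebraic) deformation quantization. We prove that all of them do. The quantization is defined on all of $C_c^\infty(M)$ and for all $\hbar\in[0,1]$, is completely positive, and satisfies Dirac's commutator rule with error $O(\hbar^2)$. For a bracket that violates the Jacobi identity, the construction gives error $O(\hbar^{4/3})$, and we prove that this rate is optimal.

## 1. Introduction

Throughout, $M$ is a second countable smooth manifold without boundary, of dimension $m\ge1$. A bivector field $\pi$ defines a bracket $\{f,g\}=\pi(df,dg)$. It is *Poisson* if the Jacobi identity holds.

A *strict deformation quantization* [R2, Definition 1] consists of:

- a dense \*-subalgebra $A\subset C_0(M)$ closed under the bracket;
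- a closed set $I\subset\mathbb R$ having $0$ as a non-isolated point;
- for each $\hbar\in I$, a product $\times_\hbar$, an involution and a C\*-norm $\|\cdot\|_\hbar$ on $A$, equal to the usual ones at $\hbar=0$.

The completions must form a continuous field of C\*-algebras, and
$$\|(f\times_\hbar g-g\times_\hbar f)/\hbar-i\{f,g\}\|_\hbar\to0\qquad(\hbar\to0).$$
The quantization is *flabby* if $A\supset C_c^\infty(M)$. In the weaker notion of *strict quantization*, one only has linear maps $Q_\hbar$ from $A$ to the fibres of the field, and their ranges need not be algebras. Such maps are *Hermitian* if $Q_\hbar(\bar f)=Q_\hbar(f)^*$.

Kontsevich [Ko] proved that every Poisson manifold has a formal deformation quantization. Rieffel called the corresponding C\*-algebraic existence problems "the most basic questions" [R2, Questions 9 and 10], and noted that even the symplectic two-sphere was open. The general problem is posed again in [Kh] and [MV].

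### Previous results

Strict deformation quantizations are known for special classes, including brackets induced by $\mathbb R^d$-actions [R1], duals of nilpotent Lie algebras and certain Poisson–Lie groups (see [R2]). Hermitian strict quantizations are known, for example, for quantizable compact Kähler manifolds [BMS] and for duals of integrable Lie algebroids [LR].

Natsume, Nest and Peter [NNP] constructed non-Hermitian strict quantizations of compact symplectic manifolds with $\pi_2=0$ and exact fundamental group. The most general result I know is Li's theorem [Li] that every bivector field has a strict quantization. Li also proves that, unless $\pi=0$, his maps are not Hermitian and cannot be restricted to a strict deformation quantization. The recent paper [SQ] gives a new proof of the existence of strict quantizations for parallelizable manifolds.

### New results

From now on $A=C_c^\infty(M)$. Error terms refer to the operator norm, and their constants may depend on the functions involved.

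**Theorem 1.** *Let $(M,\pi)$ be a Poisson manifold. There are a Hilbert space $H$ and linear maps $Q_\hbar:A\to\mathcal L(H)$, $0<\hbar\le1$, with the following properties.*

1. *Each $Q_\hbar$ extends to a completely positive contraction on $C_0(M)$.*
2. *Each $Q_\hbar$ is injective on $A$, and $Q_\hbar(A)$ is closed under products and adjoints. The induced product on $A$ is separately continuous in the usual topology.*
3. *For each $f\in A$, the map $\hbar\mapsto Q_\hbar(f)$ is norm continuous.*
4. *For all $f,g\in A$,*
$$\|Q_\hbar(f)\|=\|f\|_\infty+O(\hbar),\qquad Q_\hbar(f)Q_\hbar(g)=Q_\hbar(fg)+O(\hbar),$$
$$[Q_\hbar(f),Q_\hbar(g)]=i\hbar\,Q_\hbar(\{f,g\})+O(\hbar^2).$$

*In particular, $M$ has a flabby, completely positive strict deformation quantization over $[0,1]$, with complex conjugation as the involution.*

This settles Questions 9 and 10 of [R2]: there is no obstruction. It also answers Question 24, on whether the two notions of existence differ, and Questions 26 and 27, on positivity.

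**Theorem 2.** *For an arbitrary bivector field, Theorem 1 holds with the three errors replaced by $O(\hbar^{2/3})$, $O(\hbar^{2/3})$ and $O(\hbar^{4/3})$, respectively.*

**Theorem 3.** *Let $\pi$ be a bivector field. Suppose that, along some sequence $\hbar\downarrow0$, Hermitian linear maps $Q_\hbar:A\to\mathcal L(H_\hbar)$ satisfy*
$$\|Q_\hbar(f)\|\to\|f\|_\infty,\qquad [Q_\hbar(f),Q_\hbar(g)]=i\hbar\,Q_\hbar(\{f,g\})+o(\hbar^{4/3})$$
*for all $f,g\in A$. Then $\pi$ is Poisson.*

Thus Rieffel's axioms do not force the Jacobi identity, even with positivity. The commutator estimate of Theorem 1, however, can be achieved exactly when the Jacobi identity holds.

### Method and scope

We use Berezin quantization, as Măntoiu, Purice and Richard [MPR] do for a particle in a variable magnetic field. They average coherent-state projections to obtain a positive, gauge-covariant Berezin quantization, and derive its asymptotics by comparison with a Weyl calculus.

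We apply the standard non-magnetic form of this scheme to a symplectic realization of $M$. Such a realization is in general incomplete, and cutting it off destroys Dirac's rule near the edge. The new step is to use covariance under Hamiltonian flows to remove the edge. Generalized gauge transformations move each cell of the realization into the interior without changing the observables. Sending the cells to orthogonal copies of the Hilbert space gives an approximate isometry, and we compress to its cokernel. This last device is a semiclassical version of the scaling elements of Blackadar and Cuntz [BC]. A separate perturbation argument then closes the range under multiplication.

The resulting algebras are large and not canonical. I make no claim about preserving units, symplectic leaves or K-theory. Two natural strengthenings already fail for $S^2$. Rotation equivariance is impossible [R2, Example 14], and so is a second-order quantization in the sense of Hawkins over an interval [Ha].

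## 2. Berezin and Weyl quantization on $T^*M$

Embed $M$ properly in a Euclidean space. Let $d$ be the Euclidean distance, and give $M$ the induced complete Riemannian metric. Identify $M$ with the zero section of $\mathrm{pr}:T^*M\to M$. On $T^*M$ we use the bracket
$$\{a,b\}=\partial_xa\cdot\partial_\xi b-\partial_\xi a\cdot\partial_xb.$$
The semiclassical parameter is $h\in(0,1]$.

Fix a locally finite atlas $(V_\alpha)$ with $\operatorname{diam}V_\alpha\le1$, each $V_\alpha$ being identified with a bounded open subset of $\mathbb R^m$. Choose $\psi_\alpha,\psi'_\alpha\in C_c^\infty(V_\alpha;[0,1])$ with $\sum\psi_\alpha^2=1$ and $\psi'_\alpha=1$ near $\operatorname{supp}\psi_\alpha$. For $z=(y,\eta)\in\mathbb R^{2m}$ put
$$\varphi_z(x)=(\pi h)^{-m/4}e^{i(x-y)\cdot\eta/h-|x-y|^2/2h}.$$
On the space $L^2(M)$ of half-densities define
$$\Pi_h(z)=(2\pi h)^{-m}\sum_\alpha\psi'_\alpha(y)\,|\psi_\alpha\varphi_z\rangle\langle\psi_\alpha\varphi_z|,$$
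$$B(a)=\int_{T^*M}a(z)\Pi_h(z)\,dz,\qquad W(a)=\sum_\alpha\psi_\alpha\operatorname{Op}^w_h(\psi'_\alpha a)\psi_\alpha,$$
where each summand is computed in its own chart.

The operator $\Pi_h(z)$ is positive and norm smooth in $(h,z)$. The coherent-state resolution of the identity gives $B(1)\le1$. Hence $B$ is completely positive, and
$$\|B(a)\|\le\|a\|_\infty,\qquad B(a)^2\le B(a^2)\quad\text{for real }a.\tag{1}$$
Also $B(a)=1_ZB(a)1_Z$, where $Z$ is the closed $1$-neighbourhood of $\mathrm{pr}(\operatorname{supp}a)$.

Let $D=\frac14\sum\psi_\alpha^2\Delta_\alpha$, where $\Delta_\alpha$ is the Euclidean Laplacian in the coordinates $(y,\eta)$ on $T^*V_\alpha$.

**Lemma 4.** *Uniformly for $a,b$ in bounded subsets of $C_c^\infty(T^*M)$,*
$$W(a)W(b)=W\big(ab+\tfrac{ih}2\{a,b\}\big)+O(h^2),\qquad B(a)=W(a+hDa)+O(h^2),\tag{2}$$
$$B(a)B(b)=B(ab)+O(h),\qquad [B(a),B(b)]=ihB(\{a,b\})+O(h^2),\tag{3}$$
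$$B(a)B(b)=O(h^2)\quad\text{if }\operatorname{supp}a\cap\operatorname{supp}b=\emptyset,\tag{4}$$
$$\|B(a)\|\ge\|a\|_\infty-O(h).\tag{5}$$

*Proof.* We use the standard composition, pseudolocality and $L^2$-boundedness theorems of the Weyl calculus [Z, Chapter 4]. We also use that the Weyl symbol of an operator on half-densities is coordinate invariant modulo $O(h^2)$ [Z, Chapter 9].

The operator $\psi\operatorname{Op}_h^w(a)\psi$ has Weyl symbol $\psi^2a+O(h^2)$, because the two first-order terms cancel. Thus $W(a)$ has Weyl symbol $a+O(h^2)$ in every chart, which gives the first formula in (2).

On $\mathbb R^m$, the coherent-state operator with symbol $a$ has Weyl symbol $e^{h\Delta/4}a=a+\frac h4\Delta a+O(h^2)$. This gives the second formula. Statements (3) and (4) follow from (2).

For (5), test $W(a)$ on a cut-off coherent state centred at a maximum point $z$ of $|a|$. The expectation is $a(z)+O(h)$. ∎

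A *Hamiltonian family* $\Phi_r$, $0\le r\le1$, will mean a finite composition of time-one maps of real Hamiltonians $g_r$ on $T^*M$ that are smooth in $(r,z)$ and supported in a fixed compact set. **In all operator formulas, $r=\sqrt h$.**

**Lemma 5 (covariance).** *For every Hamiltonian family there are unitaries $U$, norm continuous in $h$, such that*
$$B(a)U=UB(a\circ\Phi_r)+O(h),$$
*uniformly for $a$ in bounded subsets of $C_c^\infty(T^*M)$.*

*Proof.* This is the usual Egorov argument, and it suffices to treat one Hamiltonian. Put $U_s=e^{-isB(g_r)/h}$. Let $a_s$ be $a$ composed with the time-$s$ flow, so that $\partial_sa_s=\{a_s,g_r\}$. By (3),
$$\partial_s\big(U_sB(a_s)U_s^*\big)=U_s\Big(B(\{a_s,g_r\})-\tfrac ih[B(g_r),B(a_s)]\Big)U_s^*=O(h).$$
Integrate over $[0,1]$ and take $U=U_1$. ∎

## 3. Realizations and gauge transformations

Let $N\subset T^*M$ be an open neighbourhood of $M$. A smooth family of maps $t_r:N\to M$, $0\le r\le1$, is *admissible* if it satisfies two conditions.

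**(A1)** Each $t_r$ is a submersion with $t_r|_M=\mathrm{id}$. For $(x,\xi)\in N$ we have $|\xi|<1$ and $d(t_r(x,\xi),x)<1$.

**(A2)** For each $z\in N$ there is a Hamiltonian family with $\Phi_0(z)\in M$ and
$$d\big(t_r(\Phi_r(z')),t_r(z')\big)\le Cr^2$$
for all $z'$ near $z$ and all small $r\ge0$.

For $t_r=\mathrm{pr}$, condition (A2) is met by cut-off versions of the ordinary gauge transformations $\xi\mapsto\xi-dg$.

**Lemma 6.**

(a) *If $\pi$ is Poisson, there is an admissible family $t_r=t$, independent of $r$, with*
$$\{f\circ t,g\circ t\}=\{f,g\}\circ t.$$

(b) *For any $\pi$, there is an admissible family such that, locally uniformly,*
$$\{f\circ t_r,g\circ t_r\}=r\{f,g\}\circ t_r+O(r^2).$$

*Proof.* (a) We use the realization theorem of Karasev and Weinstein [Ka, W2]; see [CM] for a direct proof. It says that $M$ is a closed Lagrangian submanifold of a symplectic manifold that has a Poisson submersion $t$ onto $M$ with $t|_M=\mathrm{id}$. By the Lagrangian neighbourhood theorem [W1], we may take this manifold to be a neighbourhood $N$ of the zero section in $T^*M$, with its canonical bracket.

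Shrink $N$ to obtain (A1). Then replace $N$ by a union of coordinate boxes around points of $M$, in each of which $t$ is a projection and $M$ is the zero slice. Now every point of $N$ is joined to $M$ by a path in its $t$-fibre.

Since $t$ is a Poisson submersion, the Hamiltonian vector fields of the functions $f\circ t$ span an involutive distribution of rank $m$. Fix $z\in N$. By the Frobenius theorem there are real $g_1,\dots,g_m\in C_c^\infty(N)$, with independent differentials at $z$, such that $\{g_i,f\circ t\}=0$ for all $f$ on a fixed neighbourhood of $z$. Their Hamiltonian vector fields are tangent to the fibres near $z$ and form a basis of $\ker dt_z$.

For small $s\in\mathbb R^m$, the time-one map of $\sum s_ig_i$ therefore preserves $t$ near $z$. By the inverse function theorem, the images of $z$ under these maps fill a neighbourhood of $z$ in its fibre.

Write $z\sim z'$ if some finite composition of compactly supported time-one maps sends $z$ to $z'$ and preserves $t$ near $z$. This is an equivalence relation whose classes are open in the fibres. Hence each class contains the fibre component of each of its points, and so meets $M$. This proves (A2), with $C=0$.

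(b) Let $(\Lambda\xi)^i=-\frac12\sum_j\pi^{ij}\xi_j$, and define
$$t_r(x,\xi)=\exp_x(r\Lambda\xi),\qquad |r|\le1.$$
Condition (A1) holds on a small enough $N$. In coordinates, $t_r^i=x^i-\frac r2\sum_j\pi^{ij}\xi_j+O(r^2)$, locally with all derivatives. Direct substitution gives
$$\{f\circ t_r,g\circ t_r\}=r\{f,g\}\circ t_r+O(r^2),\qquad\{f\circ t_r,g\circ t_{-r}\}=O(r^2).\tag{6}$$

Given $z=(x,\xi)$, choose a real $g\in C^\infty(M)$ with $dg_x=\xi$. Choose a real $u\in C_c^\infty(T^*M)$ equal to $1$ near the segment from $z$ to $(x,0)$. Let $\Phi_r$ be the time-one map of $u\cdot(g\circ t_{-r})$. Then $\Phi_0(z)=(x,0)$.

For small $r$, trajectories starting near $z$ stay in the interior of $\{u=1\}$. By (6), $f\circ t_r$ changes along them at rate $O(r^2)$. Taking for $f$ the coordinates of the Euclidean embedding proves (A2). ∎

## 4. Removing the edge

Fix a smooth positive probability density $\mu$ on $M$. Call a family of maps $P_h:A\to\mathcal L(H)$ *regular* if
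$$P_h(f)=\int_Mf\,q_h\,d\mu,$$
where $q_h(x)$ is self-adjoint, and $q$ and its $x$-derivatives of order at most two are jointly norm continuous on $(0,1]\times M$.

Let $(t_r)$ be admissible. Choose $\kappa\in C^\infty(T^*M;[0,1])$ with support in $N$ and with $\kappa=1$ on an open neighbourhood $N_1$ of $M$. For $f\in A$ put
$$\tilde f=\kappa\cdot(f\circ t_r),\qquad T_f=B(\tilde f).$$
By (A1), $\tilde f$ stays in a bounded subset of $C_c^\infty(T^*M)$ as $r$ varies. Let $H=L^2(M)\otimes\ell^2$. Operators on $L^2(M)$ act on the first factor.

**Proposition 7.** *There are operators $0\le e=e_h\le1$ on $H$ such that $P_h(f)=eT_fe$ is a regular family with $q_h\ge0$ and $\int q_h\,d\mu\le1$, and*
$$\|P_h(f)\|=\|f\|_\infty+O(h),\qquad P_h(f)P_h(g)=P_h(fg)+O(h),\tag{7}$$
$$[P_h(f),P_h(g)]=ih\,eB\big(\kappa\{f\circ t_r,g\circ t_r\}\big)e+O(h^2).\tag{8}$$

*Proof.* We first set up notation that handles noncompact $M$. Let $\mathcal A$ be the \*-algebra of uniformly bounded families $X_h\in\mathcal L(H)$ such that:

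- for some $R$ independent of $h$, we have $1_KX_h1_{K'}=0$ whenever $d(K,K')>R$;
- $h\mapsto X_h1_K$ is norm continuous for each compact $K\subset M$.

For $X\in\mathcal A$, write $X=O_{\rm loc}(h^k)$ if $X1_K=O(h^k)$ for every compact $K$. By the first property, these families form two-sided \*-ideals, and orders add under multiplication. For a product containing a factor $B(a)$, with $a$ supported in a fixed compact set, $O_{\rm loc}$ and $O$ are equivalent.

Lemma 4 gives (3) and (4), with $O_{\rm loc}$, for smooth symbols supported in $\{|\xi|\le1\}$. Indeed, only a compact part of such a symbol acts near a given compact set $K$.

**Step 1: construction.** Choose $\vartheta\in C^\infty(T^*M;[0,\pi/2])$ with support $F\subset N_1$ and with $\vartheta=\pi/2$ on an open neighbourhood $N_2$ of $M$. Put
$$\chi=\sin\vartheta,\qquad\beta=1-\cos\vartheta.$$
Then $2\beta-\beta^2=\chi^2$, and $\beta=1$ on $N_2$.

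By (A2), $F$ has a locally finite cover by open sets $O_j\Subset N_1$, $j\ge1$, with the following properties. The set $\mathrm{pr}(O_j)$ has diameter at most $1$. A Hamiltonian family $\Phi_{j,r}$ satisfies the estimate of (A2) on $O_j$, and $\Phi_{j,0}(\overline{O_j})\subset N_2$.

Choose real $\chi_j\in C_c^\infty(O_j)$ with $\sum\chi_j^2=\chi^2$, discarding any that vanish identically. Choose $\beta_j\in C_c^\infty(\Phi_{j,0}(O_j);[0,1])$ equal to $1$ near $\Phi_{j,0}(\operatorname{supp}\chi_j)$. All of $\beta,\chi_j,\beta_j$ are supported in $F$.

On $O_j$ we have $t_0\circ\Phi_{j,0}=t_0$. By (A1), $\Phi_{j,0}$ therefore moves base points of $O_j$ by less than $2$. Since $\mathrm{pr}|_F$ is proper, only finitely many $\chi_j$ and $\beta_j$ are nonzero over any compact subset of $M$.

Let $U_j$ be the unitaries of Lemma 5. Let $S_0,S_1,\dots$ be isometries of $\ell^2$ with mutually orthogonal ranges. Define
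$$c=1-B(\beta),\qquad v_j=B(\beta_j)U_jB(\chi_j),\qquad v=\sum_{j\ge1}v_j\otimes S_j,\qquad w=c+v.$$
By (1),
$$v^*v=\sum_jv_j^*v_j\le\sum_jB(\chi_j^2)=B(\chi^2),\qquad c^2\le1-B(\chi^2).$$
Hence the series for $v$ converges strongly, and $w^*w\le2(c^2+v^*v)\le2$. The support properties show that $w\in\mathcal A$. Finally, put
$$e_0=1-ww^*,\qquad e=2e_0^2-e_0^4.$$
Since $-1\le e_0\le1$, we have $0\le e\le1$.

**Step 2: $e$ is almost a projection.** For small $r$, $\beta_j\circ\Phi_{j,r}=1$ on $\operatorname{supp}\chi_j$. Lemma 5 and (3) give
$$v_j=U_jB(\chi_j)+O(h).\tag{9}$$
Consequently $v^*v=B(\chi^2)+O_{\rm loc}(h)$. Also $c^2=1-B(\chi^2)+O_{\rm loc}(h)$. Since $(1-\beta)\beta_j=0$, we have $cv=O_{\rm loc}(h)$. Therefore
$$w^*w=1+O_{\rm loc}(h),\qquad e_0^2-e_0=w(w^*w-1)w^*=O_{\rm loc}(h).$$
It follows that
$$e(1-e)=(e_0^2-e_0)^2(1+e_0)^2(2-e_0^2)=O_{\rm loc}(h^2).\tag{10}$$

**Step 3: $e$ almost commutes with the observables.** For small $r$, both $\kappa$ and $\kappa\circ\Phi_{j,r}$ equal $1$ on $\operatorname{supp}\chi_j$. Thus (A2) gives
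$$\|(\tilde f\circ\Phi_{j,r}-\tilde f)\chi_j\|_\infty=O(r^2)=O(h).$$
Using (9), Lemma 5, (3) and (1), we obtain
$$T_fv_j=U_jB\big((\tilde f\circ\Phi_{j,r})\chi_j\big)+O(h)=U_jB(\chi_j\tilde f)+O(h)=v_jT_f+O(h).$$
For all but finitely many $j$, both $T_fv_j$ and $v_jT_f$ vanish identically. Also $[c,T_f]=O(h)$. Hence $[w,T_f]=O(h)$. Taking adjoints and replacing $f$ by $\bar f$ gives the same estimate for $w^*$. Thus
$$[e,T_f]=O(h).\tag{11}$$

In $eT_f(1-e^2)T_ge$, substitute $eT_f=T_fe+[e,T_f]$ and $T_ge=eT_g+[T_g,e]$. Three of the four resulting terms contain the factor $e(1-e^2)$, and the fourth contains two commutators. By (10) and (11), all four are $O(h^2)$. Therefore
$$P_h(f)P_h(g)=eT_fT_ge+O(h^2).\tag{12}$$

**Step 4: $e$ does not see the edge.** Suppose that $a$ ranges over a bounded subset of $C_c^\infty(T^*M)$ and vanishes on $N_1$. Its support misses $F$. By (4), both $(w-1)B(a)$ and $(w^*-1)B(a)$ are $O(h^2)$. Since $e_0=-(w-1)-w(w^*-1)$, we get
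$$eB(a)=O(h^2).\tag{13}$$
The symbols
$$\tilde f\tilde g-\widetilde{fg},\qquad\{\tilde f,\tilde g\}-\kappa\{f\circ t_r,g\circ t_r\}$$
are of this kind. So (12), (3) and (13) prove (8) and the second formula in (7).

**Step 5: the norm.** The bound $\|P_h(f)\|\le\|f\|_\infty$ follows from (1). For the lower bound, choose $x_0$ with $|f(x_0)|=\|f\|_\infty$, and $a\in C_c^\infty(N_2;[0,1])$ with $a(x_0,0)=1$. Consider the contraction $E=B(a)\otimes S_0S_0^*$.

We have $v^*E=0$, because $S_0$ does not occur in $v$. We have $cE=O(h)$, because $(1-\beta)a=0$. Thus $w^*E=O(h)$, and so $eE=E+O(h)$. By (3) and (5),
$$\|P_h(f)\|\ge\|EeT_feE\|\ge\|B(a^2\tilde f)\|-O(h)\ge\|f\|_\infty-O(h).$$

**Step 6: regularity.** The map $(h,z)\mapsto(h,t_{\sqrt h}(z))$ is a submersion and is proper on $(0,1]\times\operatorname{supp}\kappa$. Integrating $\kappa\Pi_h\,dz$ along its fibres gives $T_f=\int fq_h^0\,d\mu$, with $q_h^0(x)\ge0$ jointly norm smooth.

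For $x$ in a compact set, $q_h^0(x)=1_Kq_h^0(x)1_K$ with a fixed compact $K$. Since $e\in\mathcal A$, the density $q_h=eq_h^0e$ has the required continuity. Its total mass is $eB(\kappa)e\le1$. ∎

## 5. Closing the range under multiplication

The next proposition does not involve the bracket. Its proof uses a smooth tensor algebra, as in [Cu], and Pełczyński's decomposition method.

**Proposition 8.** *Let $P_\hbar$ be a regular family on an infinite-dimensional Hilbert space $H$, with density $q_\hbar$. Let $\varepsilon:(0,1]\to(0,1]$ be continuous. There are a direct sum $H'$ of copies of $H$ and a jointly norm continuous self-adjoint function $k_\hbar(x)\in\mathcal L(H')$, with $\|k_\hbar(x)\|\le\varepsilon(\hbar)$, such that*
$$Q_\hbar(f)=\int f\,(q_\hbar+k_\hbar)\,d\mu$$
*is injective on $A$ and has range closed under products and adjoints. Here $q_\hbar$ acts diagonally on $H'$. The induced product on $A$ is separately continuous.*

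*Proof.* We will take $Q_\hbar=\rho_\hbar L_\hbar$, where $L_\hbar$ is a linear isomorphism from $A$ onto a free algebra and $\rho_\hbar$ is a faithful representation of that algebra.

The atlas index $\alpha$ runs over an initial segment of $\mathbb N$, which is finite exactly when $M$ is compact. Let $s$ be the space of rapidly decreasing sequences, and let $\Sigma=\bigoplus_\alpha s$ be the locally convex direct sum. All linear isomorphisms and splittings below are topological and respect the involutions.

**Step 1: a free algebra containing $A$.** Regard each $V_\alpha$ as a subset of a torus. Let $(\eta_{\alpha n})_{n\ge2}$ be the real trigonometric orthonormal basis of that torus, ordered by frequency. Put
$$f_{\alpha n}=\psi_\alpha\eta_{\alpha n},\qquad\lambda_{\alpha n}(f)=\int f\psi_\alpha\eta_{\alpha n}\,dx=\int fg_{\alpha n}\,d\mu,$$
where $g_{\alpha n}\in A$ is real. Then $f=\sum\lambda_{\alpha n}(f)f_{\alpha n}$.

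Take self-adjoint letters $X_{\alpha n}$. Give the nonempty word $\mathbf w=X_{\alpha_1n_1}\cdots X_{\alpha_ln_l}$ the weight $\omega(\mathbf w)=n_1\cdots n_l\ge2^l$. Let $\mathcal F$ consist of the series $\sum c_{\mathbf w}\mathbf w$ that involve finitely many values of $\alpha$ and satisfy
$$\sum|c_{\mathbf w}|\,\omega(\mathbf w)^p<\infty\qquad\text{for all }p.$$
We topologize $\mathcal F$ as a direct sum of Fréchet spaces, grouping words by their largest index $\alpha$. Since $\omega$ is multiplicative, $\mathcal F$ is a \*-algebra with separately continuous product.

Embed $A$ in $\mathcal F$ by $f\mapsto\sum\lambda_{\alpha n}(f)X_{\alpha n}$. The length-one part of $\mathcal F$ is a copy of $\Sigma$. It splits as $A\oplus K$, where $K$ is the kernel of the map $X_{\alpha n}\mapsto f_{\alpha n}$.

The part of length at least two is also isomorphic to $\Sigma$. To see this, fix $\alpha$, and list the words of length at least two with largest index $\alpha$ by increasing weight $\omega_1\le\omega_2\le\cdots$. Choose $p$ with $\alpha\sum_{n\ge2}n^{-p}\le\frac12$. Then $\sum_j\omega_j^{-p}\le1$, so $\omega_j\ge j^{1/p}$. The words $X_{\alpha2}X_{\alpha n}$ show that $\omega_j\le2j+2$. This summand is therefore a copy of $s$. Replacing each pair $\mathbf w\ne\mathbf w^*$ by $\mathbf w+\mathbf w^*$ and $i(\mathbf w-\mathbf w^*)$ makes its basis self-adjoint.

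Next we show that $K\oplus\Sigma\cong\Sigma$. For a complemented subspace $E\subset\Sigma$, let $s(E)$ be the space of sequences in $E$ that lie in one finite partial sum of $\Sigma$ and decrease rapidly there. Since $s(s)\cong s$,
$$\Sigma\cong s(\Sigma)=s(A)\oplus s(K)\cong s(A)\oplus s(K)\oplus K\cong\Sigma\oplus K,$$
where the middle isomorphism is the shift. We conclude that
$$\mathcal F=A\oplus\bigoplus_\alpha Z_\alpha,\qquad Z_\alpha\cong s.\tag{14}$$
Let $(z_{\alpha n})_{n\ge2}$ be the self-adjoint basis of $Z_\alpha$ corresponding to the unit vectors of $s$.

**Step 2: faithful representations.** Let $H'=\bigoplus_YH$, where $Y=(Y_{\alpha n})$ runs over all families of self-adjoint contractions on $H$. Put $\widehat Y_{\alpha n}=\bigoplus_YY_{\alpha n}$. Choose $\delta_{\alpha n}\in(0,1]$ with $\sum\delta_{\alpha n}\|g_{\alpha n}\|_{C^2}\le\frac12$, and set
$$\rho_\hbar(X_{\alpha n})=P_\hbar(f_{\alpha n})+\varepsilon(\hbar)\delta_{\alpha n}\widehat Y_{\alpha n}.$$
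For finitely many $\alpha$ and for $\hbar$ in a compact subset of $(0,1]$, these operators have norm at most $2^p$ for some $p$. Then $\|\rho_\hbar(\mathbf w)\|\le\omega(\mathbf w)^p$. So $\rho_\hbar$ extends to a \*-representation of $\mathcal F$. These representations are equicontinuous locally in $\hbar$ and pointwise norm continuous in $\hbar$.

On $A$ we have
$$\rho_\hbar(f)=\int f\,(q_\hbar+\varepsilon y)\,d\mu,\qquad y=\sum\delta_{\alpha n}g_{\alpha n}\widehat Y_{\alpha n},\qquad\|y\|_{C^2}\le\tfrac12.\tag{15}$$

To prove faithfulness, suppose that $\rho_\hbar(c)=0$. Consider only the letters whose index $\alpha$ occurs in $c$. Write $c(T)$ for the value of the series $c$ at a bounded family $T$ of operators on $H$, and put $T^0=(P_\hbar(f_{\alpha n}))$.

For perturbations $Y$ supported on a fixed finite set of letters, the function $Y\mapsto c(T^0+Y)$ is entire. It vanishes for all small self-adjoint $Y$, so it vanishes identically. Enlarging the finite set and using dominated convergence gives $c(T)=0$ for every finitely supported family $T$.

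Given a word $\mathbf w=X_{i_1}\cdots X_{i_l}$, choose orthonormal vectors $\xi_0,\dots,\xi_l$ and let $T_i=\sum_{j:\,i_j=i}|\xi_{j-1}\rangle\langle\xi_j|$. Then $c_{\mathbf w}=\langle\xi_0,c(T)\xi_l\rangle=0$. Hence $c=0$.

**Step 3: isomorphisms $A\to\mathcal F$.** Choose a locally finite family of disjoint open sets $\Omega_\alpha\cong\mathbb R^m$ in $M$, one for each index $\alpha$. Choose a real $b\in C_c^\infty(\mathbb R^m)$ with
$$\sum_{l\in\mathbb Z}\int b(x_1+2\pi l,x')^2\,dx'=1/\pi\qquad\text{for all }x_1.$$
For $j\ge1$ and $n\ge2$ define, in the chart $\Omega_\alpha$,
$$\phi_{\alpha jn}(x)=b(x)\cos(\nu_{jn}x_1),\qquad\nu_{jn}=(j+n)^2+j.$$
The frequencies are distinct, so these functions are orthonormal for $dx$. The coefficients of $f\in A$ with respect to them decrease rapidly. They can be written as $\int f\gamma_{\alpha jn}\,d\mu$, where $\gamma_{\alpha jn}$ is real and smooth, is supported in $\operatorname{supp}b\subset\Omega_\alpha$, and is bounded by a constant $C_\alpha$. Thus
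$$A=A'\oplus\bigoplus_\alpha E_\alpha,$$
where $E_\alpha$ consists of the rapidly decreasing series in the $\phi_{\alpha jn}$, and $A'$ is the common kernel of the coefficient functionals.

Given numbers $\tau_\alpha\ge1$, we define $L:A\to\mathcal F$. On $A'$ it is the identity. To define it on $E_\alpha$, drop the index $\alpha$ and put
$$l=\lfloor\tau\rfloor,\qquad\theta=\tfrac\pi2(\tau-l),\qquad\zeta_n=(-1)^ln^{-\tau}z_n.$$
Then set
$$L\phi_{jn}=\begin{cases}\phi_{jn},&j<l,\\ \cos\theta\,\zeta_n+\sin\theta\,\phi_{ln},&j=l,\\ -\sin\theta\,\zeta_n+\cos\theta\,\phi_{ln},&j=l+1,\\ \phi_{j-1,n},&j>l+1.\end{cases}$$
These vectors depend continuously on $\tau$, including at integers. Multiplication by $n^{-\tau}$ is an automorphism of $s$, so $L$ maps $E_\alpha$ isomorphically onto $E_\alpha\oplus Z_\alpha$. By (14), $L$ is an isomorphism from $A$ onto $\mathcal F$.

**Step 4: choice of the parameters.** Fix $\alpha$. Two integrations by parts in (15) give $\|\rho_\hbar(\phi_{jn})\|\le C\nu_{jn}^{-2}$. Equicontinuity gives $\|\rho_\hbar(z_n)\|\le Cn^p$. Here $C$ and $p$ are locally uniform in $\hbar$. Moreover,
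$$\sum_{j,n}\|\rho_\hbar(L\phi_{jn}-\phi_{jn})\|\le3\sum_{j\ge\lfloor\tau\rfloor}\sum_n\|\rho_\hbar(\phi_{jn})\|+2\sum_{n\ge2}n^{1-\tau}\|\rho_\hbar(z_n)\|.$$
The right side tends to zero as $\tau\to\infty$, locally uniformly in $\hbar$. Choose a continuous function $\tau_\alpha(\hbar)$ for which it is at most $\varepsilon(\hbar)/(2C_\alpha)$. The spare factor $n$ in the last sum ensures that the series on the left converges locally uniformly in $\hbar$.

Let $L_\hbar$ be the resulting isomorphism, and put $Q_\hbar=\rho_\hbar L_\hbar$. This map is injective, and its range is the \*-algebra $\rho_\hbar(\mathcal F)$. The induced product $L_\hbar^{-1}(L_\hbar f\cdot L_\hbar g)$ is separately continuous. The density of $Q_\hbar$ is $q_\hbar+k_\hbar$, where
$$k_\hbar=\varepsilon y+\sum_{\alpha,j,n}\gamma_{\alpha jn}\,\rho_\hbar(L_\hbar\phi_{\alpha jn}-\phi_{\alpha jn}).$$
This function is self-adjoint and jointly continuous. Since the $\Omega_\alpha$ are disjoint, $\|k_\hbar(x)\|\le\varepsilon(\hbar)$. ∎

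## 6. Proofs of Theorems 1 and 2

If $\pi$ is Poisson, apply Proposition 7 to the family of Lemma 6(a), with $h=\hbar$. Then (7) and (8) are the three estimates of Theorem 1, for the maps $P_h$.

For general $\pi$, use Lemma 6(b). By (1) and (8),
$$[P_h(f),P_h(g)]=ih^{3/2}P_h(\{f,g\})+O(h^2).$$
Taking $h=\hbar^{2/3}$ gives the three estimates of Theorem 2.

In either case, let $q_\hbar$ denote the resulting density, and put $\varepsilon=e^{-1/\hbar}<\frac12$. Apply Proposition 8 to the density $(1-2\varepsilon)q_\hbar+\varepsilon\cdot1$. It produces maps $Q_\hbar$ with properties 2 and 3, whose densities $q'_\hbar$ satisfy
$$(1-2\varepsilon)q_\hbar\le q'_\hbar\le(1-2\varepsilon)q_\hbar+2\varepsilon.$$
Thus $q'_\hbar\,d\mu$ is a positive operator-valued measure of total mass at most $1$, which proves property 1. Also $\|Q_\hbar(f)-P_h(f)\|\le4\varepsilon\|f\|_\infty$, so all three estimates persist.

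It remains to check Rieffel's definition. For $\hbar>0$ put
$$f\times_\hbar g=Q_\hbar^{-1}\big(Q_\hbar(f)Q_\hbar(g)\big),\qquad\|f\|_\hbar=\|Q_\hbar(f)\|.$$
Let $p$ be a noncommutative polynomial without constant term. The function
$$\hbar\mapsto\|p(Q_\hbar(f_1),\dots,Q_\hbar(f_n))\|$$
is continuous on $(0,1]$ by property 3. By the norm and product estimates, it tends to $\|p(f_1,\dots,f_n)\|_\infty$ as $\hbar\to0$. These sections form a \*-algebra that is dense in each completion. They therefore define a continuous field of C\*-algebras over $[0,1]$ with fibre $C_0(M)$ at zero [Di, §§10.2–10.3]. Dirac's condition follows from the commutator estimate. ∎

**Remark.** In [R1], Rieffel prescribes the whole first-order term of the product. For Poisson $\pi$, the symmetric normalization can also be achieved if positivity is dropped. Replace $T_f$ by $B(\tilde f-hD\tilde f)=W(\tilde f)+O(h^2)$. This changes $T_f$ by $O(h)$, so (11) and (12) still hold. The new family is regular, as one sees by integrating by parts in $D$. Then (2), (13) and Proposition 8 give a flabby Hermitian strict deformation quantization with
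$$\big\|f\times_\hbar g-fg-\tfrac{i\hbar}2\{f,g\}\big\|_\hbar=O(\hbar^2).$$

## 7. Proof of Theorem 3

The commutator error cannot be controlled inside a second commutator, so we exponentiate and use a group identity instead. The appearance of the Jacobiator as a phase is reminiscent of Jackiw's three-cocycle [Ja].

For real $f\in A$ put $X_j(f)=\hbar^{j/3-1}Q_\hbar(f)$. These operators are self-adjoint, and $X_j(f)=o(1)$ for $j\ge4$. The hypothesis gives
$$\tfrac1i[X_j(f),X_l(g)]=X_{j+l}(\{f,g\})+o(1)\qquad(j,l\ge1).\tag{16}$$

Work in the group of sequences of unitaries, modulo those that tend to $1$ in norm. Let $u_j(f)$ be the class of $e^{iX_j(f)}$, and let $G$ be the subgroup generated by these classes. We use the elementary bounds
$$\|e^{iX}-e^{iY}\|\le\|X-Y\|,\qquad\|e^{i(X+Y)}-e^{iX}e^{iY}\|\le\tfrac12\|[X,Y]\|$$
for self-adjoint $X,Y$. With (16), they show that $u_3(f+g)=u_3(f)u_3(g)$, that every $u_3(f)$ is central in $G$, and that the $u_2(f)$ commute with one another.

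Write $\sigma^f_s(Y)=e^{-isX_1(f)}Ye^{isX_1(f)}$, so that $\partial_s\sigma_s^f(Y)=\sigma_s^f\big(\frac1i[X_1(f),Y]\big)$. Integrating (16) successively gives, uniformly for $|s|\le1$,
$$\begin{aligned}\sigma_s^f(X_3(g))&=X_3(g)+o(1),\\ \sigma_s^f(X_2(g))&=X_2(g)+sX_3(\{f,g\})+o(1),\\ \sigma_s^f(X_1(g))&=X_1(g)+sX_2(\{f,g\})+\tfrac{s^2}2X_3(\{f,\{f,g\}\})+o(1).\end{aligned}$$
With the notation $(x,y)=x^{-1}y^{-1}xy$, the second line gives
$$(u_2(g),u_1(f))=u_3(\{f,g\}).\tag{17}$$

By the third line, $(u_1(g),u_1(f))$ is the class of $V(1)$, where
$$V(s)=e^{-isX_1(g)}e^{is(X_1(g)+Y)},\qquad Y=X_2(\{f,g\})+\tfrac12X_3(\{f,\{f,g\}\}).$$
Put $Z=X_3(\{g,\{f,g\}\})$. Then
$$V'(s)=i\sigma^g_s(Y)V(s)=i\big(Y+sZ+o(1)\big)V(s).$$
Since $[Y,Z]=o(1)$, the derivative of $e^{-is^2Z/2}e^{-isY}V(s)$ is $o(1)$. Hence $V(1)=e^{iY}e^{iZ/2}+o(1)$, and
$$(u_1(g),u_1(f))=u_2(\{f,g\})\,u_3(a)\quad\text{for some real }a\in A.\tag{18}$$

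By (17) and (18), $G$ is nilpotent of class at most three. In such a group the Hall–Witt identity reads
$$((x,y),z)\,((y,z),x)\,((z,x),y)=1.$$
Take $x=u_1(f)$, $y=u_1(g)$ and $z=u_1(k)$. Equations (17) and (18) give $((x,y),z)=u_3(\{\{f,g\},k\})$. Therefore $u_3(J)=1$, where
$$J=\{\{f,g\},k\}+\{\{g,k\},f\}+\{\{k,f\},g\}.$$
This means that $\|e^{iQ_\hbar(J)}-1\|\to0$.

After rescaling $f$, we may assume that $\|J\|_\infty\le1$. Then $\|Q_\hbar(J)\|\le2$ for small $\hbar$, and the spectral theorem gives $\|Q_\hbar(J)\|\to0$. Hence $J=0$. Since $f,g,k$ were arbitrary real elements of $A$, the bracket satisfies the Jacobi identity. ∎
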